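\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cA}{\mathcal A}
\newcommand{\g}{\mathfrak g}
\newcommand{\fu}{\mathfrak u}
\newcommand{\ft}{\mathfrak t}
\newcommand{\jj}{\mathsf j}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Res}{\operatorname{Res}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Spectral curves and instantons]{Spectral curves and the construction of instantons for an arbitrary simple gauge group}
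\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An algebraic construction of generic framed instantons on $\R^4$ is given for every charge and every compact simple group, the exceptional groups included. The data are real spectral curves labelled by the affine Dynkin diagram, subject to one polynomial congruence for each vertex. They define a nonsingular instanton precisely when an explicit quadratic form is nondegenerate of a prescribed signature. The $L^2$ metric on the moduli space and its hyperk\"ahler potential are computed from the same data.
\end{abstract}

\maketitle

\section{Introduction}

The construction of Atiyah, Drinfeld, Hitchin and Manin \cite{ADHM} reduces the anti-self-duality equations on $\R^4$, for a classical gauge group, to finitely many algebraic equations. It also yields the hyperk\"ahler metric on the moduli space \cite{Mac}. Finding a counterpart for $G_2$, $F_4$, $E_6$, $E_7$ and $E_8$ is a long-standing problem (see, e.g., \cite[\S4.3]{Tach} and \cite[\S1]{CFHM}). An exceptional instanton can be viewed as an orthogonal one, but one then has to recognise the ADHM matrices for which the holonomy reduces.

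In charge one the moduli space and its metric are known, through the minimal nilpotent orbit \cite{Kr}. In higher charge most of what is known concerns the underlying complex variety. It is a space of rational curves in a homogeneous space of the loop group \cite{At2,BFG}. Physicists expect it to be the Coulomb branch attached to the affine Dynkin diagram with one additional vertex \cite{IS,CFHM}, and have computed Hilbert series in this way; see \cite{BFN} for mathematical results in this direction. Such descriptions do not say which real sections of the twistor space are instantons, and so they give neither the connections nor the metric.

We give here a construction which does, and which is stated in terms of the Cartan matrix alone. To an instanton we attach a curve $P_i=0$ in $T\PP^1$ and a polynomial $Q_i$ for each vertex $i$ of the affine Dynkin diagram. They satisfy
$$\pm Q_iQ_i^\dagger\equiv \eta^{\delta_{i0}}\prod_{j\neq i}P_j^{-a_{ji}}\pmod{P_i}.$$
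Theorem \ref{main} identifies the complement of a nowhere dense real-analytic subset of the moduli space with the set of solutions in general position for which one explicit quadratic form has the right signature. Theorem \ref{metric} expresses the $L^2$ metric and its hyperk\"ahler potential through $P_i$ and $Q_i$. No differential equations or period conditions remain. Unlike the ADHM construction, this one is not a hyperk\"ahler quotient, and the non-generic instantons appear in it only as limits.

The closest precedents come from monopoles. Spectral curves labelled by a Dynkin diagram, with a splitting of their intersections, were introduced by Murray \cite{Mur}, and for periodic instantons by Garland and Murray \cite{GM}. Hurtubise and Murray \cite{HM} characterised the data of generic monopoles for classical groups; their condition is the vanishing of cohomology along a flow of line bundles, together with a positivity condition. Bielawski \cite{Bie} described matricial polynomials by data of this kind and derived the associated metrics from the generalised Legendre transform \cite{LR}. We use his device of dividing a section by its conjugate to obtain Darboux coordinates \cite[\S8.2]{Bie}. For a fixed complex structure our coordinates are of the type used for based maps to flag manifolds in \cite{FKMM,BFG,BDF}, and the congruences are the relations proposed for quiver Coulomb branches in \cite{BDG}.

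The results are stated in \S\ref{data}. In \S\ref{conics} we describe framed bundles on $\PP^2$, away from codimension two, by restricting them to a pencil of conics, and in \S\ref{sympl} we compute the symplectic form. Nonsingularity is treated in \S\ref{lines}. The point there is that the tangent space to the moduli space is one of the vector spaces in the monad of the adjoint bundle. As a result, the connection is nonsingular as soon as the metric is definite at the corresponding point.

\section{Instantons and framed bundles}\label{review}

We fix notation and collect the known results which will be used.

Let $K$ be a compact, simply connected, simple Lie group with complexification $G$, and write $K=\{g\in G;\ g^*g=1\}$. Let $T\subset G$ be a $*$-invariant maximal torus and $U^\pm$ a pair of opposite maximal unipotent subgroups normalised by $T$. Let $\alpha_1,\dots,\alpha_r$ be the simple roots, $\alpha_0$ the lowest root, and $I=\{0,\dots,r\}$. For $i\in I$ choose root vectors $e_i$ and $f_i=e_i^*$ for $\pm\alpha_i$ with $[e_i,f_i]=\alpha_i^\vee$. Normalise the invariant form on $\g$ by $(\alpha_0^\vee,\alpha_0^\vee)=2$ and put
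$$a_{ij}=\alpha_j(\alpha_i^\vee),\qquad d_i=\tfrac12(\alpha_i^\vee,\alpha_i^\vee)=(e_i,f_i),\qquad b_{ij}=-(\alpha_i^\vee,\alpha_j^\vee)=-d_ia_{ji}.$$
For a charge $k\geq1$, positive integers $m_i$ are defined by
$$m_0=k,\qquad \sum_{i\in I}m_i\alpha_i^\vee=0.$$
Their sum is $m=kh^\vee$, where $h^\vee$ is the dual Coxeter number.

\subsection{Bundles on $\PP^2$}
Let $[z_0:z_1:z_2]$ be coordinates on $\PP^2$. A $G$-bundle is \emph{framed} if it is trivialised on $\ell_\infty=\{z_0=0\}$. Framed bundles of charge $k$ have no automorphisms, and they form a smooth fine moduli space $\cM_k$ of dimension $2m$ \cite{BFG}. The tangent space at $E$ is $H^1(\ad E(-1))$. Multiplication by $z_0$ identifies $H^1(\ad E(-2))$ with it, and Serre duality gives a holomorphic symplectic form \cite{Bot}
$$\Omega(v,v')=\langle z_0^{-1}v,v'\rangle .$$
It is invariant under translations of $\C^2$, and has weight $2$ under the action of $\C^*$ by dilations.

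\subsection{Bundles on $\PP^3$}
We write points of $\PP^3$ as $[z:\pi]$, with $z=(z_1,z_2)$ and $\pi=(\pi_0,\pi_1)$, and put $\zeta=\pi_1/\pi_0$. The real structure is
$$[z:\pi]\mapsto[\jj z:\jj\pi],\qquad \jj(a,b)=(-\bar b,\bar a).$$
A bundle $E$ framed on $\ell_\infty=\{\pi=0\}$ is \emph{real} if this map lifts to $E$, antiholomorphically and compatibly with the framing and with $g\mapsto (g^*)^{-1}$.

Pulling $E$ back by $z\mapsto[z:\pi]$ gives a $\C^*$-equivariant map $\pi\mapsto E_\pi\in\cM_k$, i.e.\ a section of
$$Z=\bigl(\cM_k\times(\C^2\setminus0)\bigr)/\C^*\longrightarrow\PP^1.$$
Conversely, a section gives a bundle on the blow-up $p:\tilde\PP^3\to\PP^1$ of $\ell_\infty$, trivialised on the exceptional divisor $D$, and this descends to $\PP^3$. The normal bundle of the section is $N=R^1p_*\ad E(-D)$, the other direct images being zero. Since $p^*\cO(1)=\cO(1)(-D)$, the Leray spectral sequence gives
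\begin{equation}\label{leray}
H^0(\PP^1,N(-l))=H^1(\PP^3,\ad E(-l)),\qquad l=1,2.
\end{equation}
The form $\Omega$ identifies $N$ with $N^*(2)$. Hence $N\simeq\cO(1)^{\oplus2m}$ if and only if $H^0(N(-2))=0$.

\subsection{Instantons}\label{inst}
Let $M_k$ be the moduli space of $K$-instantons of charge $k$ on $\R^4$, framed at infinity. It is a nonempty manifold of dimension $4m$. Its points correspond to the real framed bundles which are trivial on every real line, and these satisfy $H^1(\ad E(-2))=0$ \cite{AHS,At}. Thus $M_k$ is open in the real locus of the complex manifold of sections of $Z$ with normal bundle $\cO(1)^{\oplus 2m}$.

The $L^2$ metric on $M_k$ is hyperk\"ahler, with K\"ahler forms $\omega_1,\omega_2,\omega_3$. The form
\begin{equation}\label{twisted}
\omega(\zeta)=(\omega_2+\sqrt{-1}\,\omega_3)+2\sqrt{-1}\,\omega_1\zeta+(\omega_2-\sqrt{-1}\,\omega_3)\zeta^2
\end{equation}
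is a constant multiple of the pull-back of $\Omega$ by $E\mapsto E_{(1,\zeta)}$, since both are given on deformations $a,a'$ of the connection by $\int(a\wedge a')\wedge dz_1\wedge dz_2$. If $X$ is the vector field generated by dilations, then $\frac12|X|^2$ is a hyperk\"ahler potential, and it is a constant multiple of $\int_{\R^4}|x|^2|F|^2$. For unitary groups see \cite{Don,Mac}; the general case follows by taking a faithful representation.

\section{Spectral data}\label{data}

We consider polynomials in $\pi_0,\pi_1,\eta$ which are homogeneous for the weights $1,1,2$. They are sections of line bundles on $T\PP^1$, the total space of $\cO(2)$. Put
$$f^\dagger(\pi,\eta)=\overline{f(\jj\pi,-\bar\eta)}.$$
It is convenient to add a vertex $\circ$ joined to $0$. We set $\hat I=I\cup\{\circ\}$, $b_{i\circ}=b_{\circ i}=\delta_{i0}$, $P_\circ=\eta$ and $Q_\circ=1$. Given polynomials $P_i$, $i\in I$, monic in $\eta$, we write
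$$\Pi_i=\prod_{j\in\hat I,\ j\neq i}P_j^{\,b_{ij}/d_i},$$
and we denote by $\Delta$ the product of the discriminants and of the pairwise resultants of the $P_i$, $i\in\hat I$, with respect to $\eta$ (one factor for each unordered pair). Let $S_i\subset T\PP^1$ be the curve $P_i=0$.

\begin{definition}\label{def}
\emph{Spectral data} of charge $k$ are polynomials $P_i,Q_i$, $i\in I$, such that:
\begin{itemize}
\item[(i)] $P_i=\eta^{m_i}+\cdots$ has weight $2m_i$ and $P_i^\dagger=(-1)^{m_i}P_i$, while $Q_i$ has weight $2m_i+\delta_{i0}$ and degree less than $m_i$ in $\eta$;
\item[(ii)] $P_i$ divides $(-1)^{m_i}Q_iQ_i^\dagger+\Pi_i$;
\item[(iii)] the zeros of $\Delta$ on $\PP^1$ are simple;
\item[(iv)] for distinct $i,j\in\hat I$ we have $S_i\cap S_j=D_{ij}\cup D_{ji}$, where
$$D_{ij}=\{p\in S_i\cap S_j;\ Q_i^\dagger(p)\,Q_j(p)\neq0\}.$$
\end{itemize}
\end{definition}

By (iii), the curves are smooth and simply branched over $\PP^1$, and they meet transversally, away from their ramification points. By (ii), the union in (iv) is disjoint when $b_{ij}\neq0$. The quotient
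$$\nu_i=(-1)^{m_i}Q_i/Q_i^\dagger$$
is a rational function on $S_i$ with divisor $\sum_{j\neq i}(b_{ij}/d_i)(D_{ij}-D_{ji})$.

Let $\cV$ be the space of tuples $R=(R_i)_{i\in I}$ of polynomials of weights $2m_i-2$. Its dimension is $\sum m_i^2$. To $R$ we associate the rational functions $\phi_i=R_i/\partial_\eta P_i$ on $S_i$, and we put $\phi_\circ=0$. Define a quadratic form on $\cV$ by
\begin{equation}\label{H}
\cH(R)=\sum_{i\in I}d_i\sum_{p}\frac{d\log\nu_i}{d\eta}(p)\,\Res_p\bigl(\phi_i^2\,d\zeta\bigr)
+\sum_{i\neq j}b_{ij}\sum_{p\in D_{ij}}\frac{\bigl(\phi_i(p)-\phi_j(p)\bigr)^2}{\eta_i'(p)-\eta_j'(p)}.
\end{equation}
In the first term $p$ runs over the ramification points of $S_i\to\PP^1$. The second term is a sum over ordered pairs in $\hat I$, and $\eta_i'$ is the slope $d\eta/d\zeta$ of $S_i$. We use the chart $\pi=(1,\zeta)$, and over $\zeta=\infty$ the coordinates $(-1/\zeta,\eta/\zeta^2)$.

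Call $R$ real if $R_i^\dagger=(-1)^{m_i-1}R_i$ for all $i$. For such an $R$, conjugate points contribute conjugate terms to \eqref{H}, so $\cH$ is a real quadratic form. By its signature we mean the number of positive squares minus the number of negative ones.

\begin{theorem}\label{main}
Let $K$ be any compact simply connected simple Lie group and $k\geq1$. There is an open dense subset $M_k^\circ\subset M_k$, with real-analytic complement, and a natural bijection between $M_k^\circ$ and the set of spectral data of charge $k$ for which $\cH$ is nondegenerate of signature $\pm kh^\vee$.
\end{theorem}

\begin{theorem}\label{metric}
Let $\eta_{ia}(\zeta)$, $a=1,\dots,m_i$, be the points of $S_i$ over a general $\zeta$, and $\nu_{ia}(\zeta)$ the values of $\nu_i$ at them. There are nonzero constants $c,c'$ such that, on $M_k^\circ$, the K\"ahler forms \eqref{twisted} of the $L^2$ metric are given by
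\begin{equation}\label{form}
\omega(\zeta)=c\sum_{i\in I}d_i\sum_{a=1}^{m_i}d\log\nu_{ia}(\zeta)\wedge d\eta_{ia}(\zeta),
\end{equation}
and its hyperk\"ahler potential by
\begin{equation}\label{potential}
\int_{\R^4}|x|^2|F|^2=c'\sum_{i\in I}d_i\sum_{a=1}^{m_i}\eta_{ia}(\zeta)\,\frac{d\log\nu_{ia}(\zeta)}{d\zeta}.
\end{equation}
In particular, the last sum is independent of $\zeta$.
\end{theorem}

The proofs occupy the next three sections. Remark \ref{recover} explains how to obtain the connection from its data.

\section{Framed bundles and a pencil of conics}\label{conics}

In this section polynomials depend on $\eta$ only. Let $\cZ_k$ be the set of tuples $(P_i,Q_i^+,Q_i^-)_{i\in I}$, with $P_i$ monic of degree $m_i$ and $\deg Q_i^\pm<m_i$, which satisfy the following conditions (we put $Q_\circ^\pm=1$):
\begin{itemize}
\item[(Z1)] $P_i$ divides $Q_i^+Q_i^-+\Pi_i$;
\item[(Z2)] no three of the $P_i$, $i\in\hat I$, have a common root, and at a common root of $P_i$ and $P_j$, $i\neq j$, one of $Q_i^-Q_j^+$, $Q_j^-Q_i^+$ is nonzero.
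\end{itemize}
At each root of $P_i$ one of $Q_i^\pm$ is a unit, and it determines the other modulo the corresponding local factor of $P_i$. The $P_i$ and the residue classes of these units are therefore local coordinates. Thus $\cZ_k$ is a manifold of dimension $2m$, and the projection $\cZ_k\to\C^m$ given by the $P_i$ is a submersion whose image omits only a set of codimension at least two. Over $\{\Delta\neq0\}$ the fibres are $(\C^*)^m$, so $\cZ_k$ is connected.

\begin{proposition}\label{fibre}
There is an open subset $\cM_k^\circ\subset\cM_k$, with complement of codimension at least two, and a biholomorphism $\cM_k^\circ\simeq\cZ_k$.
\end{proposition}

We prove this by restricting bundles to the conics
$$C_\eta=\{z_1z_2=\eta z_0^2\},\qquad\eta\in\C.$$
They all pass through $p_+=[0:0:1]$ and $p_-=[0:1:0]$. (A fibration by conics is used for unitary instantons on the Taub--NUT space in \cite{CH}.)

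\subsection{Flagged bundles on a line}\label{flagged}
Let $z$ be a coordinate on $\PP^1$. A \emph{flagged bundle} is a $G$-bundle with reductions to $U^+$ at $z=0$ and to $U^-$ at $z=\infty$. Adapted trivialisations $\psi_+$ over $z\neq\infty$ and $\psi_-$ over $z\ne0$ are related by $\psi_+=\psi_-g$. The loop $g$ is defined up to $\hat U^-g\,\hat U^+$, where $\hat U^+$ (resp.\ $\hat U^-$) consists of loops which extend over $0$ (resp.\ $\infty$) with value in $U^+$ (resp.\ $U^-$).

By the Birkhoff decomposition \cite[Ch.~8]{PS}, the loop group is the disjoint union of the sets $\hat U^-\mathsf wT\hat U^+$, with $\mathsf w$ in the affine Weyl group. The codimension of such a set is the length of $\mathsf w$. We call $\mathsf w$ the \emph{position} of the flagged bundle. In position $1$ the factorisation
$$g=n_-\Lambda n_+,\qquad n_\pm\in\hat U^\pm,\quad\Lambda\in T,$$
is unique. The flagged bundle then has no automorphisms and is classified by $\Lambda$.

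Put $\hat e_i=z^{\delta_{i0}}e_i$, $\hat f_i=z^{-\delta_{i0}}f_i$, $x_i(c)=\exp c\hat e_i$ and $y_i(c)=\exp c\hat f_i$. The coefficient of $\hat e_i$ is a homomorphism $\hat U^+\to\C$, and we denote its value on $n_+$ by $q_i^+$. Similarly $q_i^-$ is the coefficient of $\hat f_i$ in $n_-$. Finally, let
$$\gamma_i(a)=y_i(-1/a)\,\alpha_i^\vee(a)\,x_i(1/a).$$
This is the matrix $\left(\begin{smallmatrix}a&1\\-1&0\end{smallmatrix}\right)$ in the $i$-th copy of $SL_2$. It is holomorphic at $a=0$, where it represents the simple reflection $s_i$.

\begin{lemma}\label{normal}
Near a point with position $s_is_j$, $i\neq j$, any holomorphic family of flagged bundles is given by
\begin{equation}\label{nf}
g=\gamma_i(a_i)\,t\,\gamma_j(a_j),
\end{equation}
with holomorphic functions $a_i,a_j$ vanishing at the point and a holomorphic map $t$ to $T$. Where $a_ia_j\neq0$, we have $\Lambda=\alpha_i^\vee(a_i)\,t\,\alpha_j^\vee(a_j)$ and
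\begin{equation}\label{qs}
q_i^-=-\frac1{a_i},\qquad q_i^+=\frac{a_i}{\alpha_i(\Lambda)},\qquad q_j^+=\frac1{a_j},\qquad q_j^-=-\frac{a_j}{\alpha_j(\Lambda)},
\end{equation}
the other $q_l^\pm$ being zero. For a position of length one the same holds with either of the two outer factors in \eqref{nf} omitted.
\end{lemma}

\begin{proof}
Let $g_0=\gamma_i(0)t\gamma_j(0)$. A complement to $\hat\fu^++\Ad_{g_0}^{-1}\hat\fu^-$ in the loop algebra is spanned by $\ft$, $\hat f_j$ and $\Ad_{\gamma_j(0)}^{-1}\hat f_i$. As $\gamma_i^{-1}d\gamma_i=\hat f_i\,da$, these are the directions obtained by varying $t,a_j,a_i$. Hence the map $(n_-,a_i,t,a_j,n_+)\mapsto n_-\gamma_i(a_i)t\gamma_j(a_j)n_+$ is a submersion, with finite-dimensional kernel, and the implicit function theorem in a Banach loop group gives \eqref{nf}. Since $x_i$ and $y_j$ commute, \eqref{nf} can be rearranged as $y_i(q_i^-)y_j(q_j^-)\Lambda x_i(q_i^+)x_j(q_j^+)$, with the stated values. Length one is treated in the same way.
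\end{proof}

Consider now a family over a small disc, as in the lemma, with position $1$ away from the centre. A change of trivialisations alters the $q_l^\pm$ by holomorphic functions. Thus $\Lambda$ and the principal parts of the $q_l^\pm$ are invariants of the family. By \eqref{qs}, $a_iq_i^+$ and $a_jq_j^-$ are holomorphic, and they vanish at the centre unless $s_i$ and $s_j$ commute. So the invariants determine the position.

\begin{lemma}\label{unique}
The germ of such a family is determined, up to a unique isomorphism, by its position, by $\Lambda$, and by the principal parts of $q_i^-$ and $q_j^+$. In length one, either one of the two nonzero principal parts suffices.
\end{lemma}

\begin{proof}
Let $(\tilde a_i,\tilde t,\tilde a_j)$ give the same invariants as $(a_i,t,a_j)$. Then $c=1/a_i-1/\tilde a_i$ is holomorphic, $\tilde a_i/a_i$ is a unit, and $\tilde t=\alpha_i^\vee(a_i/\tilde a_i)\,t\,\alpha_j^\vee(a_j/\tilde a_j)$. A computation in $SL_2$ gives
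$$\gamma_i(\tilde a_i)\,\alpha_i^\vee(a_i/\tilde a_i)=y_i(c)\,\gamma_i(a_i)\,x_i(c\tilde a_i/a_i).$$
The factor $x_i$ can be moved to the far right, because $T$ and the $j$-th copy of $SL_2$ conjugate it into $\hat U^+$. The symmetric argument applies to $j$. The isomorphism is unique since it is so on the punctured disc.
\end{proof}

\subsection{The pencil}
Let $Y\subset\PP^2\times\C$ be the family of the conics $C_\eta$. It is a smooth surface with two disjoint sections $p_\pm$. A framed bundle pulls back to a bundle on $Y$ with reductions to $U^\pm$ along $p_\pm$, which we call a \emph{flagged family}.

\begin{lemma}\label{pencil}
Pull-back is a bijection between framed bundles on $\PP^2$ and flagged families which have position $1$ for large $\eta$ and satisfy $\Lambda(\eta)\to1$ as $\eta\to\infty$. Both directions are compatible with holomorphic parameters.
\end{lemma}

\begin{proof}
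Let $\bar Y\subset\PP^2\times\PP^1$ be the closure of $Y$. Its fibre over $\infty$ is the double line $2\ell_\infty$. A framed bundle is trivial on this fibre, since $H^1(\ell_\infty,\cO(-1))=0$, and hence on a neighbourhood of it, since $H^1(\cO_{2\ell_\infty})=0$. In such a trivialisation the framings along $p_+$ and $p_-$ differ by a $G$-valued holomorphic function equal to $1$ at $\infty$. The conditions at infinity follow.

Conversely, a flagged family satisfying them is, for large $\eta$, canonically isomorphic to the one with transition function $\Lambda(\eta)$. It therefore extends canonically to $\bar Y$, with a trivialisation over $\infty$. Bundles on $\PP^1$ with unipotent structure group are trivial, so this trivialisation extends uniquely along $p_\pm$, compatibly with the reductions. The map $\bar Y\to\PP^2$ contracts exactly these two sections. The minimal resolution of $\bar Y$ is obtained from $\PP^2$ by blowing up twice over each of $p_\pm$, and our bundle is trivial on all four exceptional curves. It descends through each blow-up in turn to a framed bundle on $\PP^2$. The two constructions are mutually inverse, and each step can be performed with parameters.
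\end{proof}

The functions $z=z_1/z_0$ and $z=z_0/z_2$ define two maps $Y\to\PP^1\times\C$, which send $p_+$ to $0$ and $p_-$ to $\infty$. They are isomorphisms over $\eta\neq0$. Over $\eta=0$ the first contracts the line $z_1=0$, and the second the line $z_2=0$. A bundle which is trivial on one of these lines descends under the corresponding map, and \S\ref{flagged} then applies at $\eta=0$ as well. (Compare the description of Coulomb branches by two charts in \cite{Tel}.)

We define $\cM_k^\circ$ as the open set of those $E$ for which:
\begin{itemize}
\item the position on $C_\eta$ has length at most two for all $\eta\neq0$;
\item $E$ is trivial on one of the lines of $C_0$ and, after contracting that line, its position has length at most one.
\end{itemize}

\begin{lemma}\label{codim}
The complement of $\cM_k^\circ$ has codimension at least two.
\end{lemma}

\begin{proof}
A framed bundle is nontrivial on only finitely many lines through $p_+$ or $p_-$. So only finitely many of its translates are nontrivial on both lines of $C_0$, and such bundles have codimension at least two.

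Fix $C=C_\eta$, and let $\cA\subset\ad E|_C$ consist of the sections with values in $\fu^+$ at $p_+$ and in $\ft+\fu^-$ at $p_-$. The normal space to the Birkhoff stratum is $H^1(C,\cA)$; this is unaffected by contracting a line on which $E$ is trivial. We claim that
$$H^1(\PP^2,\ad E(-1))\to H^1(C,\cA)$$
is onto. As $K_C=\cO(-1)$, the dual of the target consists of the $s\in H^0(C,\ad E)$ with $s(p_+)\in\ft+\fu^+$ and $s(p_-)\in\fu^-$. The dual map is the coboundary $\delta$ of
\begin{equation}\label{seq}
0\to\ad E(-2)\to\ad E\to\ad E|_C\to0 .
\end{equation}
If $\delta s=0$, then $s$ extends to $\PP^2$. The extension is constant on $\ell_\infty$, with value in $(\ft+\fu^+)\cap\fu^-=0$. Since $H^0(\ad E(-1))=0$, we get $s=0$, which proves the claim.

For each fixed $\eta$, a position of length $l$ therefore occurs in codimension $l$. This deals with $l\geq2$ at $\eta=0$. Letting $\eta$ vary lowers the codimension by at most one, which deals with $l\geq3$.
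\end{proof}

\begin{proof}[Proof of Proposition \ref{fibre}]
From now on we set $z_0=1$, and we let $q_0^+$ and $q_0^-$ be the coefficients of $z_2^{-1}e_0$ and $z_1^{-1}f_0$. Compared with \S\ref{flagged}, this multiplies $q_0^+$ by $\eta$ if $z=z_1$, and multiplies $q_0^-$ by $\eta$ if $z=1/z_2$.

Let $E\in\cM_k^\circ$. Its position differs from $1$ for finitely many $\eta$. Let $P_i$ be the monic polynomial whose divisor is locally that of the function $a_i$ in Lemma \ref{normal}. It is the least common denominator of $q_i^+$ and $q_i^-$. Write the sum of the principal parts of $q_i^\pm$ as $Q_i^\pm/P_i$. The quotient of $\Lambda$ by $\prod_i\alpha_i^\vee(P_i)$ is a holomorphic map $\C\to T$ which is meromorphic at infinity, so it is constant. From $\Lambda(\infty)=1$ we conclude that
\begin{equation}\label{Lambda}
\Lambda=\prod_{i\in I}\alpha_i^\vee(P_i),\qquad\sum_{i\in I}(\deg P_i)\,\alpha_i^\vee=0.
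\end{equation}
In the normal form near a root of $P_i$, formula \eqref{qs} gives
$$q_i^+q_i^-=-\eta^{\delta_{i0}}/\alpha_i(\Lambda)=-\Pi_i/P_i^2,$$
which is (Z1). Condition (Z2) also follows from \eqref{qs}. We obtain a point of $\cZ_{k'}$, where $k'=\deg P_0$. If $P_0(0)=0$, then exactly one of $Q_0^\pm(0)$ is nonzero, and this tells us which line of $C_0$ was contracted. Lemmas \ref{unique} and \ref{pencil} now show that the point determines $E$.

Conversely, take a point of $\cZ_{k'}$. Away from the roots of the $P_i$, $i\in I$, use the transition function $\Lambda$ of \eqref{Lambda}. Near a common root of $P_i$ and $P_j$, $i,j\in I$, at which $Q_i^-Q_j^+\neq0$, use \eqref{nf}, with $a_i,a_j$ chosen so that $q_i^-=Q_i^-/P_i$ and $q_j^+=Q_j^+/P_j$, and with $t$ determined by $\Lambda$. Near any other root use the normal form of length one. If $P_0(0)=0$, we take at that point $z=z_1$ when $Q_0^-(0)\neq0$, and $z=1/z_2$ when $Q_0^+(0)\ne0$. The pieces glue canonically, and (Z1) shows that the remaining principal parts are the given ones. Lemma \ref{pencil} produces a framed bundle.

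Both constructions are holomorphic in families, by Lemma \ref{normal} and the Weierstrass preparation and division theorems. Hence $\bigsqcup_k\cM_k^\circ\simeq\bigsqcup_{k'}\cZ_{k'}$, and comparing dimensions gives $k'=k$.
\end{proof}

\subsection{Real sections}
The set $\cM_k^\circ$ is invariant under dilations, so it defines an open subset $Z^\circ\subset Z$. Call a section of $Z$ \emph{generic} if it lies in $Z^\circ$ and $\Delta$ has only simple zeros along it.

\begin{proposition}\label{real}
Generic real sections of $Z$ correspond bijectively to spectral data of charge $k$, by $Q_i^+=Q_i$ and $Q_i^-=(-1)^{m_i}Q_i^\dagger$.
\end{proposition}

\begin{proof}
Equivariance of $\pi\mapsto E_\pi$ means that the transition functions are homogeneous of degree $0$ in $(z_1,z_2,\pi)$. Equivalently, $P_i$ has weight $2m_i$ and $Q_i^\pm/P_i$ has weight $\delta_{i0}$. Sections of $Z^\circ$ are thus tuples of polynomials in $\pi,\eta$ of these weights which satisfy (Z1) and (Z2) for each $\pi\neq0$.

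The conjugate section has the transition functions $g(\jj z,\jj\pi)^*$, where now $z=(z_1,z_2)$. This operation exchanges $\hat U^+$ and $\hat U^-$, inverts positions, and replaces $\eta$ by $-\bar\eta$. It sends $e_i$ to $f_i$ for $i\neq0$, and $z_2^{-1}e_0$ to $z_1^{-1}f_0$. Being an involution, it fixes a section exactly when $P_i^\dagger=(-1)^{m_i}P_i$ and $Q_i^-/P_i=(Q_i^+/P_i)^\dagger$. Conditions (Z1), (Z2) and genericity then become (ii)--(iv) of Definition \ref{def}.
\end{proof}

\begin{remark}\label{recover}
The section $\psi=\psi_+n_+^{-1}$ of $E$ is canonical and is regular on $\PP^3\setminus\ell_\infty$ away from the surfaces $P_i(\pi,z_1z_2)=0$. At a general point of the $i$-th surface $\psi\exp\xi_i$ is regular, where $\xi_i=z_2^{-\delta_{i0}}(Q_i/P_i)e_i$. A general real line meets these surfaces in $2m$ points. To trivialise $E$ on it, one needs a rational map $\Psi$ from the line to $G$, regular elsewhere, with $\exp(-\xi_i)\Psi$ regular at those points. In a faithful representation this is a finite linear system for the columns of $\Psi$. The connection then follows from the Ward correspondence.
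\end{remark}

\section{The symplectic form}\label{sympl}

On the part of $\cZ_k$ where $\Delta\neq0$, let $\eta_{ia}$ be the roots of $P_i$, let $\nu_{ia}=(Q_i^+/Q_i^-)(\eta_{ia})$, and put
$$\Theta=\sum_{i\in I}d_i\sum_a d\log\nu_{ia}\wedge d\eta_{ia}.$$

\begin{proposition}\label{darboux}
The form $\Omega$ is a nonzero constant multiple of $\Theta$.
\end{proposition}

\begin{proof}
We first check that $\Theta$ is holomorphic on $\cZ_k$. At the roots of $P_i$ we have $\nu_i=-\Pi_i/(Q_i^-)^2=-(Q_i^+)^2/\Pi_i$. Hence, near a common root of $P_i$ and $P_j$ with $Q_i^-Q_j^+\neq0$,
\begin{equation}\label{units}
\nu_i=u_i\,P_j^{\,b_{ij}/d_i},\qquad\nu_j=u_j\,P_i^{-b_{ij}/d_j},
\end{equation}
where $u_i,u_j$ are units and there is no equation for the index $\circ$. Near any other root, $\nu_i=u_i$ is a unit. As in \cite[\S8.2]{Bie}, the factors $P_i,P_j$ do not contribute to $\Theta$, since they give a sum of the terms $b_{ij}\,d\log(\eta_{ia}-\eta_{jb})\wedge d(\eta_{ia}-\eta_{jb})=0$. Reducing $\log u_i$ modulo the local factor of $P_i$ to $\sum_l c_l\eta^l$, we see that $u_i$ contributes $d_i\sum_l dc_l\wedge d\bigl(\sum_a\eta_{ia}^{l+1}\bigr)/(l+1)$, where $a$ runs over the roots of that factor. This is holomorphic.

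Now suppose that $\Delta(E)\neq0$. Let $w$ be a root of $P_i$ and $C=C_w$. Near $w$ write $g=t\gamma_i(a)$, and let $\rho=1/a'(w)$ be the residue of $1/a$. The pairs $(w,\rho)$, taken over all the roots, are local coordinates. Since $\Ad_{g(w)}\hat e_i\in\C\hat f_i$, the element $\hat e_i$ defines a section $s\in H^0(C,\ad E)$ with $s(p_\pm)\in\fu^\pm$. Consider the tangent vector $v_s=z_0\,\delta s$, with $\delta$ as in \eqref{seq}.

On $Y$ it is represented by the differences of the sections $\tilde s/(\eta-w)$, where the $\tilde s$ are local extensions of $s$ with values in $\fu^\pm$ along $p_\pm$. So $v_s$ does not change the flagged family over $\eta\neq w$. Near $w$ we may take extensions which are independent of $\eta$ in the trivialisations $\psi_\pm$. The deformation then multiplies $n_+$ by $x_i(\epsilon/(\eta-w))$. Thus $v_s=\partial/\partial\rho$, up to a sign fixed by conventions.

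On the other hand, $\Omega(v_s,v)=\langle\delta s,v\rangle$ is the Serre pairing on $C$ of $s$ with $v|_C$. Denote derivatives along $v$ by a dot. At $\eta=w$ we have $g^{-1}\dot g\equiv\dot a(w)\hat f_i$ modulo $\ft$. Up to a universal constant the pairing is therefore
$$\Res_{z=0}\,(\hat e_i,g^{-1}\dot g)\frac{dz}z=d_i\,\dot a(w)=-d_i\,\dot w/\rho .$$
Since $\nu_i(w)$ is $\rho^2$ times a function of the roots, the contraction of $\Theta$ with $\rho\,\partial/\partial\rho$ is $2d_i\,dw$. Hence, for some $c\neq0$, the closed form $\Omega-c\Theta$ is annihilated by the vectors tangent to the fibres of $\cZ_k\to\C^m$.

The fibres over $\{\Delta\ne0\}$ being connected, this form is pulled back from that set. Local sections of $\cZ_k\to\C^m$ and the Hartogs theorem show that it comes from a holomorphic $2$-form on all of $\C^m$. That form has weight $2$ under dilations. Every coordinate on $\C^m$ has weight at least $2$, so the form is zero.
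\end{proof}

\section{Twistor lines}\label{lines}

It remains to decide which real sections are instantons. Let $E$ be a real section with $H^0(N(-2))=0$. The space $V=H^0(N(-1))$ has dimension $2m$. It carries the skew form $\Omega$, and a quaternionic structure $\jj$ induced by the real structure of $Z$. We say that $E$ is \emph{definite} if $\Omega(v,\jj v)\neq0$ for all nonzero $v\in V$. In other words, the pseudo-hyperk\"ahler metric on the space of real sections is definite at $E$.

\begin{proposition}\label{definite}
A real section of $Z$ is an instanton if and only if $H^0(N(-2))=0$ and the section is definite.
\end{proposition}

\begin{proposition}\label{signature}
For a generic real section, $H^0(N(-2))=0$ if and only if $\cH$ is nondegenerate. In that case the section is definite if and only if $\cH$ has signature $\pm m$.
\end{proposition}

\subsection{Proof of Proposition \ref{definite}}
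By \S\ref{inst} and \eqref{leray} we may assume that $H^1(\ad E(-2))=0$. The bundle $\ad E$ is self-dual and trivial on a line. Hence it is the cohomology of a linear monad, and isomorphisms of such bundles lift uniquely to their monads \cite{ADHM,At,OSS}. Lifting the invariant form, we can write the monad as
$$A\otimes\cO(-1)\xrightarrow{\ \beta\ }W\otimes\cO\xrightarrow{\ \beta^t\ }A^*\otimes\cO(1),$$
where $W$ has a nondegenerate symmetric form and $\beta(x):A\to W$ is injective for $x\in\C^4\setminus0$. The bundle is trivial on the line through $x$ and $y$ exactly when $\beta(y)^t\beta(x)$ is invertible. The real structure, together with $\xi\mapsto\xi^*$ on $\g$, gives a conjugation on $W$ and a quaternionic structure on $A$ with $\overline{\beta(x)a}=\beta(\jj x)\jj a$.

For an instanton, the Hermitian form $(w,\bar w)$ on $W$ is positive definite, by the ADHM theorem. Conversely, if it is positive definite, then $(\beta(x)a,\beta(\jj x)\jj a)>0$ for $a\neq0$. So $\ad E$ is trivial on every real line. The same is then true of $E$, since $G$ is semisimple, and $E$ is an instanton.

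Let $x_1$ and $x_2=\jj x_1$ be the standard vectors spanning $\ell_\infty$. The form $\varpi(a,a')=(\beta(x_1)a,\beta(x_2)a')$ is skew, because $\beta^t\beta=0$, and nondegenerate, because of the framing. We have
$$W=\beta(x_1)A\oplus\beta(x_2)A\oplus\g,$$
where $\g=H^0(\ell_\infty,\ad E)$. This decomposition is orthogonal for the Hermitian form, which is positive on $\g$ and equals $\varpi(a,\jj a)$ on each of the other two summands. Therefore $E$ is an instanton if and only if $\varpi(a,\jj a)$ is positive definite.

By \eqref{leray}, $V=H^1(\PP^3,\ad E(-1))=A^*$. On a plane through $\ell_\infty$ the monad gives $H^1(\ad E(-1))=A^*$ and $H^1(\ad E(-2))=A$. Serre duality becomes the natural pairing, and multiplication by $z_0$ becomes $\pm\beta(x_2)^t\beta(x_1)$ (cf.\ \cite[Ch.~II, \S4]{OSS}). If we identify $V$ with $A$ by $\varpi$, it follows that
$$\varpi(v,\jj v)=\kappa\,\Omega(v,\jj v),$$
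with a nonzero constant $\kappa$ independent of $E$. So instantons are definite, and we have only to exclude the case where $\varpi(v,\jj v)$ is negative definite.

The translations $\partial/\partial z_1$ and $\partial/\partial z_2$ define elements $t_1,t_2\in V$, with $\jj t_1=\pm t_2$ for a fixed sign. They come from commuting symplectic vector fields on $\cM_k$, which is connected by Proposition \ref{fibre}. Hence $\Omega(t_1,t_2)$ is a constant, and $\varpi(t_1,\jj t_1)$ has the same value for every $E$ under consideration. For an instanton $t_1\neq0$, since translations move its centre of mass. This common value is thus positive. \qed

\subsection{Proof of Proposition \ref{signature}}
The coefficients of the $P_i$ define a submersion from $Z^\circ$ to the vector bundle $B=\bigoplus_{i\in I}\bigoplus_{l=1}^{m_i}\cO(2l)$. Its fibres are Lagrangian, by Proposition \ref{darboux}. We rescale $\Omega$ so that $\Omega=\Theta$. Along our section we have
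\begin{equation}\label{ext}
0\to B^*(2)\to N\to B\to0,
\end{equation}
and $H^0(B(-2))=\cV$. The coboundary $\cV\to H^1(B^*)=\cV^*$ is a bilinear form on $\cV$. Since $H^0(B^*)=0$, its kernel is $H^0(N(-2))$. Lagrangian splittings of \eqref{ext} over $\zeta\neq\infty$ and over $\zeta\neq0$ differ by a symmetric form $\epsilon$ on $B$, and the coboundary is
\begin{equation}\label{eps}
(R,R')\mapsto\Res\epsilon(R,R'),
\end{equation}
where $\Res$ is the coefficient of $\zeta^{-1}$. In particular it is symmetric.

We show that the associated quadratic form is $\pm\cH$. Varying $P_i$ by $R_i$ moves the root $\eta_{ia}$ by $-\phi_{ia}$, where $\phi_{ia}$ is the value of $\phi_i$ there. Let $\tilde R$ be the lift of $R$ to $N(-2)$ which keeps all the $\nu_{ia}$ fixed. It is meromorphic, with poles only at the zeros of $\Delta$. Near such a zero, let $\hat R$ be the lift which keeps fixed the units $u_i$ of \eqref{units}, regarded as functions of $\zeta$ and $\eta$. This lift is holomorphic, because the $P_i$ and the residue classes of the $u_i$ are coordinates on $\cZ_k$. The coboundary of $R$ is represented by the principal parts of $\hat R-\tilde R$. Up to an overall sign, its pairing with $R$ is therefore the sum of the residues of
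$$\Theta(\hat R,\tilde R)\,d\zeta=-\sum_{i,a}d_i\,\phi_{ia}\,\hat R(\log\nu_{ia})\,d\zeta .$$
The unit $u_i$ contributes $d_i\sum_a\phi_{ia}^2\,(\partial_\eta\log u_i)\,d\zeta$. This has a pole only under a ramification point $p$ of $S_i$. There $\phi_i^2d\zeta$ has at most a simple pole on $S_i$, and $\partial_\eta\log u_i(p)=(d\log\nu_i/d\eta)(p)$, because the tangent to $S_i$ is vertical. We obtain the first term of \eqref{H}. At a point of $D_{ij}$ the other factors in \eqref{units} contribute
$$b_{ij}\frac{(\phi_{ia}-\phi_{jb})^2}{\eta_{ia}-\eta_{jb}}\,d\zeta$$
plus a holomorphic form, where $a,b$ label the two sheets which meet. This gives the second term. The first assertion is proved, and we may choose signs so that \eqref{eps} is $\pm\cH$; the sign plays no role below, and we omit it.

Assume now that $\cH$ is nondegenerate. Equip $\cV\otimes H^0(\cO(1))=\cV\oplus\cV$ with the skew form
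\begin{equation}\label{skew}
\cH(R,S')-\cH(S,R')
\end{equation}
on pairs $(S,R)$ and $(S',R')$. The multiplication map $(S,R)\mapsto S+\zeta R$ to $H^0(B(-1))$ is onto, and its kernel is
$$L=\{(-\zeta u,u);\ u\in H^0(B(-3))\}.$$
The pairing of $(-\zeta u,u)$ with $(S',R')$ is $\Res\epsilon(u,S'+\zeta R')$. Thus $L$ is isotropic, and $L^\perp/L$ is the kernel of the coboundary $H^0(B(-1))\to H^1(B^*(1))$. As $H^0(B^*(1))=0$, this kernel is $V$.

The form induced on $V$ by \eqref{skew} is $\Omega$. To see this, write elements of $V$ in the splitting over $\zeta\neq\infty$ as $v=(b,\xi)$, with $b=S+\zeta R$ and with $\xi-\epsilon b$ regular at infinity. For $S'\in\cV$, the function $(\xi-\epsilon b)(S')$ represents a section of $\cO(-1)$ over $\zeta\neq0$, so it has no constant term. Hence $\xi(S')|_{\zeta=0}=\Res\zeta^{-1}\epsilon(b,S')$. Evaluating the constant $\Omega(v,v')=\xi(b')-\xi'(b)$ at $\zeta=0$, we get
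$$\Omega(v,v')=\Res\zeta^{-1}\bigl(\epsilon(b,S')-\epsilon(b',S)\bigr)=\cH(R,S')-\cH(S,R').$$

Up to sign, $\jj$ on $V$ is induced by the product of the real structure of $\cV$ and the quaternionic structure of $H^0(\cO(1))$, and this product preserves $L$. Together with \eqref{skew} it defines a Hermitian form on $\cV\otimes H^0(\cO(1))$, which is the tensor product of $\cH$ with a definite form of rank two. Passing to $L^\perp/L$ removes equally many positive and negative squares. So the signature of $\Omega(v,\jj v)$ is, up to sign, twice that of $\cH$. Since $\dim V=2m$, the second assertion follows. \qed

\subsection{Proof of Theorem \ref{main}}
Let $M_k^\circ$ consist of the instantons whose sections are generic. Propositions \ref{real}, \ref{definite} and \ref{signature} give the bijection, and we have to show that the complement of $M_k^\circ$ is real-analytic and nowhere dense.

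The function $\Delta$ extends holomorphically to $\cM_k$, by Lemma \ref{codim}. Its zero divisor is reduced, because $\cZ_k\to\C^m$ is a submersion. Consider the $1$-jets of sections of $Z$ which are based outside $Z^\circ$, or along which $\Delta$ vanishes to second order. They form a closed analytic subset of the jet bundle $J^1Z$, of codimension at least two.

Let $\mathcal S$ be the complex manifold of sections with normal bundle $\cO(1)^{\oplus2m}$. A section of this bundle is freely determined by its $1$-jet at any point, so $\mathcal S\times\PP^1\to J^1Z$ is a local biholomorphism. By the proper mapping theorem, the non-generic sections form an analytic subset of $\mathcal S$ of positive codimension. As $M_k$ is open in the real locus of $\mathcal S$, this subset contains no nonempty open subset of $M_k$. \qed

\subsection{Proof of Theorem \ref{metric}}
Formula \eqref{form} follows from \S\ref{inst} and Proposition \ref{darboux}. Let $X$ generate the dilations, so that $X\eta_{ia}=2\eta_{ia}$ and $X\nu_{ia}=0$. Let $X'$ generate the rotations of $\R^4$ induced by $\pi\mapsto(e^{-\sqrt{-1}t}\pi_0,e^{\sqrt{-1}t}\pi_1)$. The $\nu_{ia}$ are homogeneous of degree $0$ in $\pi$, so
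$$X'\log\nu_{ia}=2\sqrt{-1}\,\zeta\,\frac{d\log\nu_{ia}}{d\zeta}.$$
By \eqref{form}, $\omega(\zeta)(X,X')$ equals $-4\sqrt{-1}\,c\,\zeta$ times the sum in \eqref{potential}.

On the fibre of $Z$ over $\zeta=0$, the fields $X$ and $X'$ generate the actions of $\R_{>0}$ and of the unit circle in $\C^*$. Hence $X'=\pm I_1X$, where $I_1$ is the complex structure with K\"ahler form $\omega_1$. Then \eqref{twisted} gives $\omega(\zeta)(X,X')=\pm2\sqrt{-1}\,\zeta|X|^2$. Comparing the two expressions proves \eqref{potential}. \qed

\section{Examples}

\subsection{The basic instanton}
Let $K=SU(2)$ and $k=1$, so that $b_{01}=2$. For general linear forms $\lambda,\mu$ in $\pi$ and $\varepsilon=\pm1$, the polynomials
$$P_0=\eta-\lambda\lambda^\dagger,\qquad P_1=P_0+\varepsilon\mu\mu^\dagger,\qquad Q_0=\lambda\mu^2,\qquad Q_1=(\mu^\dagger)^2$$
are spectral data. There are no ramification points, the $\phi_i$ are constants, and
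$$\cH=\frac{2\phi_0^2}{|\lambda|^2}+\frac{4\varepsilon(\phi_0-\phi_1)^2}{|\mu|^2}.$$
Only $\varepsilon=1$ gives an instanton, so the signature condition cannot be dropped. The sum in \eqref{potential} is then $|\lambda|^2+2|\mu|^2$. This is the familiar normalised second moment of an instanton of scale $|\mu|$ centred at distance $|\lambda|$ from the origin.

\subsection{The group $G_2$}
Let $\alpha_1$ be the long simple root. Then $(m_0,m_1,m_2)=(k,2k,k)$ and $(d_0,d_1,d_2)=(1,1,3)$. The equations are
\begin{align*}
(-1)^kQ_0Q_0^\dagger+\eta P_1&\equiv0\pmod{P_0},\\
Q_1Q_1^\dagger+P_0P_2^3&\equiv0\pmod{P_1},\\
(-1)^kQ_2Q_2^\dagger+P_1&\equiv0\pmod{P_2}.
\end{align*}
Spectral data give a $G_2$-instanton of charge $k$ exactly when the form $\cH$, in $6k^2$ variables, is nondegenerate of signature $\pm4k$.

\subsection{The group $E_8$}
Here there are nine curves, of degrees $k,2k,3k,4k,5k,6k,4k,2k,3k$ over $\PP^1$. All the $d_i$ equal $1$, and $\Pi_i$ is the product of the $P_j$ over the neighbours of $i$ in $\hat I$. The form $\cH$ has $120k^2$ variables. The spectral data for which it is nondegenerate of signature $\pm30k$ make up an open dense subset of the $120k$-dimensional moduli space, and \eqref{form} is its hyperk\"ahler structure.

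\end{document}
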